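\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand\R{\mathbb R}
\newcommand\G{\mathcal G}
\newcommand\Harm{\mathcal H}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\Hess}{Hess}

\title{The girth of normed spaces and a problem of Sch\"affer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

This article has two parts. We first construct a three-dimensional normed space whose girth is larger than that of Euclidean space, which answers a question of Sch\"affer in the negative. We then show that, in infinite dimension, maximal girth does characterize inner product spaces.

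\subsection*{The girth of a sphere}

The unit sphere of a normed space is one of the most natural examples of a Finsler manifold, since the norm that defines it also measures the curves drawn on it. In 1932, Go\l{}\k{a}b \cite{Golab} proved that the unit circle of a normed plane has length between $6$ and $8$. Sch\"affer \cite{Sch67} extended this invariant to all dimensions. The \emph{girth} of a normed space is twice the infimum of the lengths of the curves on its unit sphere that join two antipodal points. An inner product space has girth $2\pi$.

Sch\"affer conjectured that a space and its dual have the same girth, and this was proved by \'Alvarez Paiva \cite{AP06}. Another of his problems (see \cite{Sch76} and the survey \cite{APsurvey}) concerns the largest possible girth:
\begin{quotation}\it\noindent
In dimension at least three, is the girth at most $2\pi$, with equality only for inner product spaces?
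\end{quotation}
Passing to a subspace cannot decrease the girth, so the inequality in dimension three would imply it in all higher dimensions.

There is evidence for a positive answer. By Dvoretzky's theorem, the girth is at most $2\pi+o(1)$ as the dimension tends to infinity. In dimension three, Ivanov's Finsler version of Pu's inequality \cite{Ivanov} bounds the square of the girth by $\pi$ times the Holmes--Thompson area of the unit sphere. That area can exceed $4\pi$, however, so this does not decide the question. To the best of my knowledge, the inequality was open in dimension three, and the equality case was open even in infinite dimension.

\subsection*{A counterexample in dimension three}

\begin{thmintro}\label{thm:A}
There exist a smooth even function $f$ on $\mathbb S^2$ and $c>0$ such that, for all small $\eps>0$,
\[
F_\eps(x)=|x|\,e^{\eps f(x/|x|)}
\]
is a smooth, strongly convex norm on $\R^3$ of girth at least $2\pi+c\eps^2$.
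\end{thmintro}

\subsection*{Rigidity in higher dimension}

From dimension five on, there is no such example near the Euclidean norm.

\begin{thmintro}\label{thm:B}
Let $n\geq5$. There exists $\delta>0$ such that every norm $F$ on $\R^n$ with $\|\log F\|_{C^{1,1}(\mathbb S^{n-1})}\leq\delta$ has girth at most $2\pi$, with equality only if $F$ is Euclidean.
\end{thmintro}

The class $C^{1,1}$ is large enough to be reached by taking quotients and subspaces. This leads to a result that assumes neither regularity nor closeness to a Euclidean norm.

\begin{thmintro}\label{thm:C}
Let $E$ be a non-Euclidean normed plane. There exist $n_0$ and $c>0$ such that every normed space of dimension at least $n_0$ that contains $E$ isometrically has girth at most $2\pi-c$.

In particular, an infinite-dimensional normed space has girth $2\pi$ if and only if it is an inner product space.
\end{thmintro}

\subsection*{Invariant measures and Laplacians}

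The idea behind Theorem \ref{thm:A} comes from Barthelm\'e's thesis \cite{Bar}. He splits the invariant volume of a geodesic flow into an angle on the fibers and a volume on the base. Averaging second derivatives along the flow against this angle gives a Laplacian. Invariance makes this operator symmetric, so that it determines the volume on the base up to a constant.

We apply this construction to an \emph{arbitrary} invariant measure of the geodesic flow of the round sphere. To second order, the girth of $F_\eps$ is the minimum of a function on the space of great circles. In dimension three, the average of this function can be made positive, and the difficulty is to go from the average to the minimum. We do so by adding rapid oscillations to $f$. An obstruction to this procedure would be an invariant measure whose Laplacian has the round symbol. Symmetry forces such a measure to be uniform, so the average is the only obstruction.

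Several other ideas are borrowed. Averaging near a metric all of whose geodesics are closed was used in systolic geometry by \'Alvarez Paiva and Balacheff \cite{APB}. Adding oscillations one at a time is Nash's method \cite{Nash}. Measures on shortest curves as certificates of extremality appear, for instance, in the work of Bavard \cite{Bavard}. The reduction to norms with a large orthogonal symmetry in Section \ref{sec:infinite} is a standard use of concentration of measure \cite{MS}.

\subsection*{Structure of this article}

Section \ref{sec:def} fixes the notations and states the results that we quote. Section \ref{sec:lap} introduces the Laplacian of an invariant measure. In Section \ref{sec:var} we compute the second variation of the girth (Theorem \ref{thm:var}) and its average (Proposition \ref{prop:mean}). Theorem \ref{thm:A} is proved in Section \ref{sec:three}, and Theorems \ref{thm:B} and \ref{thm:C} in Section \ref{sec:rigid}. We end with the cases that remain open.

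\section{Definitions}\label{sec:def}

\subsection{Notations}

All normed spaces are real, and all norms are symmetric. For $n\geq3$, let $S$ be the Euclidean unit sphere of $\R^n$. We identify its homogenized tangent bundle $HS$ with the set of orthonormal pairs $(u,v)$, and write $X$ for the generator of the geodesic flow
\[
(u,v)\mapsto(u\cos t+v\sin t,\,-u\sin t+v\cos t).
\]
Functions on $S$ are viewed as functions on $HS$ through $(u,v)\mapsto u$. They are also extended to $\R^n\smallsetminus\{0\}$ by homogeneity of degree zero.

The Grassmannian of planes in $\R^n$, or equivalently of great circles, is denoted by $\G$. The spaces $S$ and $\G$ carry their uniform probability measures; the latter is written $dP$. For an even function $f$ on $S$, we set
\[
F_f(x):=|x|e^{f(x)},\qquad \|f\|_1^2:=\int_S\left(f^2+|\nabla f|^2\right).
\]

\subsection{Basics on the girth}

We use three properties of the girth, for spaces of dimension at least two.
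\begin{itemize}
\item[(G1)] If $Z$ is a subspace of $Y$, then $\girth Y\leq\girth Z$. This is immediate.
\item[(G2)] On a finite-dimensional vector space, the girth depends continuously on the norm, for uniform convergence on bounded sets \cite{Sch67,Sch76}.
\item[(G3)] A finite-dimensional normed space and its dual have the same girth \cite{AP06}.
\end{itemize}
By (G1) and (G3), passing to a quotient of a finite-dimensional space cannot decrease the girth either.

\subsection{Spherical harmonics}

The following facts can be found in \cite{Groemer}. Let $\Harm_m$ be the space of spherical harmonics of degree $m$, on which $-\Delta$ acts by $\lambda_m=m(m+n-2)$. Let $Z_m$ be the corresponding Gegenbauer polynomial, normalized by $Z_m(1)=1$. The function $y(t)=Z_m(\cos t)$ solves
\begin{equation}\label{eq:ode}
y''+(n-2)\cot t\;y'+\lambda_my=0.
\end{equation}
For $f\in\Harm_m$ and $x,x'\in S$, we have
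\begin{equation}\label{eq:schur}
\int_{O(n)}f(Rx)f(Rx')\,dR=Z_m(\langle x,x'\rangle)\int_Sf^2.
\end{equation}
When $m$ is even, the mean of $f\in\Harm_m$ over $S\cap\nu^\perp$ is $p_mf(\nu)$ for every $\nu\in S$, where
\begin{equation}\label{eq:funk}
p_m=Z_m(0)=(-1)^{m/2}\frac{1\cdot3\cdots(m-1)}{(n-1)(n+1)\cdots(n+m-3)}\neq0.
\end{equation}

\section{The Laplacian of an invariant measure}\label{sec:lap}

Let $\mu$ be a probability measure on $HS$ invariant under the geodesic flow. We disintegrate it into its projection $\Omega^\mu$ to $S$ and probability measures $\alpha^\mu_u$ on the fibers. These play the roles of the volume and the angle of \cite{Bar}.

\begin{defin}
For $\chi\in C^\infty(S)$ and $\Omega^\mu$-almost every $u$, we set
\[
\Delta^\mu\chi(u):=(n-1)\int_{H_uS}L_X^2\chi\;d\alpha^\mu_u,
\qquad
\sigma^\mu_u:=(n-1)\int_{H_uS}v\otimes v\;d\alpha^\mu_u(v).
\]
\end{defin}

Since $L_X^2\chi(u,v)=\Hess_u\chi(v,v)$, we have $\Delta^\mu\chi=\langle\sigma^\mu,\Hess\chi\rangle$. So $\sigma^\mu$ is the symbol of $\Delta^\mu$, and its trace is $n-1$. Invariance gives $\int L_X(\chi_1L_X\chi_2)\,d\mu=0$, which is Green's formula:
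\begin{equation}\label{eq:green}
\int_S\chi_1\,\Delta^\mu\chi_2\;d\Omega^\mu=-(n-1)\int_{HS}L_X\chi_1\,L_X\chi_2\;d\mu.
\end{equation}
For the Liouville measure, $\sigma^\mu$ is the round metric and $\Delta^\mu=\Delta$. On the $2$-sphere there is a converse.

\begin{prop}\label{prop:symbol}
Let $n=3$. If $\sigma^\mu$ is the round metric $\Omega^\mu$-almost everywhere, then the image of $\mu$ in $\G$ is $dP$.
\end{prop}

\begin{proof}
We have $\Delta^\mu=\Delta$. Taking $\chi_1=1$ in \eqref{eq:green}, we see that $\Omega^\mu$ annihilates $\Harm_m$ for all $m\geq1$.

Identify a plane with its unit normals $\pm\nu$, and let $\bar\mu$ be the image of $\mu$ in $\G$. Let $\chi\in\Harm_m$, with $m\geq2$ even. Averaging $\chi$ along the flow and using \eqref{eq:funk}, we get
\[
0=\int_S\chi\,d\Omega^\mu=p_m\int_{\G}\chi(\nu)\,d\bar\mu.
\]
Even harmonics span a dense subspace of $C^0(\G)$, hence $\bar\mu=dP$.
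\end{proof}

\section{Second variation of the girth}\label{sec:var}

\subsection{A quadratic form for each great circle}

Let $f$ be an even $C^1$ function on $S$ and $P\in\G$. Parametrize $S\cap P$ at unit speed by $u(t)$, and set $v(t):=u'(t)=u(t+\pi/2)$. Let $\varphi(t):=f(u(t))$, and let $\psi(t)$ be the orthogonal projection of $\nabla f(u(t))$ to $P^\perp$.

A hat denotes the shift $t\mapsto t+\pi/2$, and a subscript $k$ denotes the coefficient of $e^{ikt}$. As $f$ is even, $\varphi$ has only even frequencies and $\psi$ only odd ones. For $k$ even and odd respectively, set
\[
b_k:=1+\frac{k^2}2+(k^2-1)\cos\frac{k\pi}2,
\qquad
c_k:=\frac{\kappa_k-1}{\kappa_k+1},\quad\text{where }\kappa_k:=k\sin\frac{k\pi}2.
\]
For $|k|=1,3,5,7,\dots$, the values of $\kappa_k$ are $1,-3,5,-7,\dots$.

\begin{defin}
We set
\begin{equation}\label{eq:Q}
Q_P(f):=\sum_{k\text{ even}}b_k|\varphi_k|^2-\frac12\sum_{k\text{ odd}}c_k|\psi_k|^2,
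\qquad
E_P(f):=\frac1{2\pi}\int_{S\cap P}\left(f^2+|\nabla f|^2\right).
\end{equation}
\end{defin}

These do not depend on the parametrization. By Parseval's identity,
\begin{equation}\label{eq:Qreal}
Q_P(f)=\frac1{2\pi}\int_0^{2\pi}\left(\frac{(\hat\varphi-\varphi)^2}2+\frac{\varphi'^2}2+\varphi'\hat\varphi'-\frac{|\psi|^2}2\right)dt+\sum_{k\text{ odd}}\frac{|\psi_k|^2}{\kappa_k+1}.
\end{equation}
Writing $Q_P(\cdot,\cdot)$ for the associated bilinear form, we have
\begin{equation}\label{eq:bound}
|Q_P(f,\tilde f)|\leq C\sqrt{E_P(f)E_P(\tilde f)},\qquad\int_\G E_P(f)\,dP=\|f\|_1^2.
\end{equation}

\begin{thm}\label{thm:var}
There exist $C,\delta_0>0$, depending only on $n$, with the following properties.
\begin{itemize}
\item[(i)] If $F_f$ is a norm and $\|f\|_{C^{1,1}}\leq\delta\leq\delta_0$, then, for every $P\in\G$,
\[
\frac1{2\pi}\girth F_f\leq1+Q_P(f)+C\delta E_P(f).
\]
\item[(ii)] If $f$ is smooth and even, then, as $\eps\to0$,
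\[
\frac1{2\pi}\girth F_{\eps f}=1+\eps^2\min_{P\in\G}Q_P(f)+O(\eps^3).
\]
\end{itemize}
\end{thm}

We first compute the length of a curve close to a great circle. Call a Lipschitz map $w\colon\R\to P^\perp$ \emph{admissible} if $w(t+\pi)=-w(t)$. Then $(u+w)/F_f(u+w)$ is a centrally symmetric closed curve on the unit sphere of $F_f$. Let $\ell_f(w)$ be its $F_f$-length over $[0,2\pi]$.

\begin{lem}\label{lem:length}
Let $w$ be admissible. If $\|f\|_{C^{1,1}}\leq\delta$ and $|w|+|w'|\leq\delta$, with $\delta$ small, then
\begin{multline*}
\frac{\ell_f(w)}{2\pi}=1+\sum_{k\text{ even}}b_k|\varphi_k|^2+\sum_{k\text{ odd}}\left(\frac{k^2-1}2|w_k|^2-(1-\kappa_k)\operatorname{Re}\langle\psi_k,\overline{w_k}\rangle\right)\\
+O\left(\delta E_P(f)+\delta\|w\|_{H^1}^2\right),
\end{multline*}
where the implied constant depends only on $n$.
\end{lem}

\begin{proof}
Set $x=u+w$, $\beta=(\log F_f(x))'$ and $y=x'-\beta x$. The speed of the curve is
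\[
\frac{F_f(y)}{F_f(x)}=\exp\left(\log|y|+f(y)-\log|x|-f(x)\right).
\]
At a given time, let $\rho=|w|+|w'|+|f(u)|+|f(v)|+|\nabla f(u)|+|\nabla f(v)|$, so that $\rho=O(\delta)$. Near $S$, the map $\nabla f$ is Lipschitz with constant $O(\delta)$. Hence
\[
\beta=\frac{\langle w,w'\rangle}{1+|w|^2}+\langle\nabla f(x),v+w'\rangle=\varphi'+O(\delta\rho),
\qquad y=v+w'-\varphi'u+O(\delta\rho).
\]
We also have $|y|^2=1+\beta^2+|w'-\beta w|^2$ and $\langle\nabla f(v),u\rangle=-\hat\varphi'$. So, up to errors $O(\delta\rho^2)$,
\begin{align*}
\log|y|&=\tfrac12\left(\varphi'^2+|w'|^2\right),& f(y)&=\hat\varphi+\langle\hat\psi,w'\rangle+\varphi'\hat\varphi',\\
\log|x|&=\tfrac12|w|^2,& f(x)&=\varphi+\langle\psi,w\rangle.
\end{align*}
Up to an error of the same order, the speed is therefore
\[
1+(\hat\varphi-\varphi)+\left[\frac{(\hat\varphi-\varphi)^2}2+\frac{\varphi'^2}2+\varphi'\hat\varphi'\right]+\left[\frac{|w'|^2-|w|^2}2+\langle\hat\psi,w'\rangle-\langle\psi,w\rangle\right].
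\]
The term $\hat\varphi-\varphi$ has mean zero. The means of the two brackets are the two sums in the statement. For the second, integrate by parts and note that $\hat\psi'+\psi$ has Fourier coefficients $(1-\kappa_k)\psi_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
In the sum over odd $k$ in Lemma \ref{lem:length}, the terms $k=\pm1$ vanish identically. Since $\kappa_k^2=k^2$, the minimum of that sum over $w$ is $-\frac12\sum c_k|\psi_k|^2$. It is attained for
\[
w_{\pm1}=0,\qquad w_k=\frac{1-\kappa_k}{k^2-1}\,\psi_k\quad(|k|\geq3).
\]
For this choice, $|kw_k|\leq2|\psi_k|$, so $\|w\|_{H^1}^2\leq CE_P(f)$. Moreover, $\sum|\psi_k|\leq C\|\psi\|_{H^1}\leq C\delta$, so $|w|+|w'|\leq C\delta$. The lemma now gives (i), and hence the upper bound in (ii).

We turn to the lower bound. For small $\eps$, the norm $F_{\eps f}$ is smooth and strongly convex. Transported radially to $S$, the Finsler metric of its unit sphere is $O(\eps)$-close to the round metric in every $C^r$ norm. By compactness, half the girth is the length of a geodesic arc from some $u_0$ to $-u_0$, and this length is $\pi+O(\eps)$.

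By the smooth dependence of solutions of differential equations on parameters, this arc is $O(\eps)$-close in $C^1$ to the great circle $u(t)$ with the same initial point and direction. Let $P$ be the plane of that circle. After reparametrization, the arc is the radial projection of $u+w$, where $w\colon[0,\pi]\to P^\perp$ vanishes at both ends and $|w|+|w'|=O(\eps)$. Extend $w$ to an admissible map. Lemma \ref{lem:length} gives
\[
\frac1{2\pi}\girth F_{\eps f}=\frac{\ell_{\eps f}(w)}{2\pi}\geq1+\eps^2Q_P(f)-O(\eps^3),
\]
with an error uniform in $P$.
\end{proof}

\subsection{Averaging over the great circles}

Set $\overline Q(f):=\int_\G Q_P(f)\,dP$. This quadratic form is $O(n)$-invariant, and it is continuous for $\|\cdot\|_1$ by \eqref{eq:bound}. By Schur's lemma, there are numbers $q_m$ such that
\[
\overline Q(f)=\sum_{m\text{ even}}q_m\int_Sf_m^2,
\]
where $f_m$ is the component of $f$ in $\Harm_m$.

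\begin{prop}\label{prop:mean}
We have
\begin{equation}\label{eq:qm}
q_m=n-1-\frac{n-3}{2(n-1)}\lambda_m+(\lambda_m-n+1)p_m.
\end{equation}
In particular,
\begin{equation}\label{eq:q4}
q_0=q_2=0,\qquad q_4=\frac{(5-n)(n+2)(n+4)}{n^2-1}.
\end{equation}
\end{prop}

\begin{rem}
The vanishing of $q_0$ and $q_2$ is expected, since $\Harm_0\oplus\Harm_2$ is the tangent space to the Euclidean norms.
\end{rem}

\begin{proof}
Take $f\in\Harm_m$ with $\int_Sf^2=1$, and let $A_k$ and $B_k$ be the averages over $\G$ of $|\varphi_k|^2$ and $|\psi_k|^2$. Only finitely many of them are non-zero.

Apply \eqref{eq:schur} at two points of a great circle at distance $t$. Then differentiate \eqref{eq:schur} once in each variable, in the same unit direction of $P^\perp$, and sum over an orthonormal basis of $P^\perp$. We obtain
\[
\sum_kA_ke^{ikt}=Z_m(\cos t),\qquad\sum_kB_ke^{ikt}=(n-2)Z_m'(\cos t).
\]
Comparing the derivative of the first identity with $\sin t$ times the second yields
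\[
B_{k-1}-B_{k+1}=2(n-2)kA_k,\qquad\text{hence}\qquad B_j=2(n-2)\sum_{k>j}kA_k\quad(j>0).
\]
For $j=1,3,5,7,\dots$, the numbers $1-c_j$ are $1,-1,\frac13,-\frac13,\dots$. So, for even $k>0$,
\[
k(c_1+c_3+\dots+c_{k-1})=\frac{k^2}2-1+\cos\frac{k\pi}2.
\]
It follows that
\begin{align*}
q_m&=\sum_{k\text{ even}}A_k\left(b_k-(n-2)\Big(\frac{k^2}2-1+\cos\frac{k\pi}2\Big)\right)\\
&=\sum_{k\text{ even}}A_k\left(n-1-\frac{n-3}2k^2+(k^2-n+1)\cos\frac{k\pi}2\right).
\end{align*}
Now $\sum A_k=1$ and $\sum A_k\cos\frac{k\pi}2=p_m$. Green's formula \eqref{eq:green} for the Liouville measure gives $\sum k^2A_k=\lambda_m/(n-1)$. Equation \eqref{eq:ode} at $t=\pi/2$ gives $\sum k^2A_k\cos\frac{k\pi}2=\lambda_mp_m$. This proves \eqref{eq:qm}, and \eqref{eq:q4} follows from \eqref{eq:funk}.
\end{proof}

\section{The girth in dimension three}\label{sec:three}

In this section $n=3$, so that $q_4=35/4>0$.

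\subsection{Corrugations}

Let $e\in S$, and let $a$ be a smooth even function on $S$ that vanishes near the great circle $S\cap e^\perp$. Define a continuous function on $\G$ by
\[
D_{e,a}(P):=\frac1{2\pi}\int_0^{2\pi}a(u)^2\left(\langle e,v\rangle^2-\langle e,\nu\rangle^2\right)dt,
\]
where $\nu$ is a unit normal to $P$.

\begin{lem}\label{lem:corr}
Let $r_\omega(u):=2\omega^{-1}a(u)\cos(\omega\langle e,u\rangle)$. For every smooth even function $f$,
\[
\lim_{\omega\to+\infty}Q_P(f+r_\omega)=Q_P(f)+D_{e,a}(P),
\]
uniformly in $P\in\G$.
\end{lem}

\begin{proof}
We only need to consider the circles that meet the support of $a$. On these, $s(t):=\langle e,u(t)\rangle$ is of the form $A\cos(t-t_0)$, with $A\geq A_0$ for some $A_0>0$ independent of $P$. The functions $2s$ and $s\pm\hat s$ have the same form, with amplitudes $2A$ and $\sqrt2A$. If $\theta$ is any of these four functions, van der Corput's lemma gives
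\begin{equation}\label{eq:vdc}
\left|\int_0^{2\pi}\chi\,e^{i\omega\theta}dt\right|\leq C\|\chi\|_{C^1}(\omega A_0)^{-1/2}.
\end{equation}
The functions $\varphi$ and $\psi$ associated with $r_\omega$ satisfy, uniformly in $P$,
\[
\varphi=O(\omega^{-1}),\quad\varphi'=-2a\langle e,v\rangle\sin(\omega s)+O(\omega^{-1}),\quad\psi=-2a\langle e,\nu\rangle\sin(\omega s)\,\nu+O(\omega^{-1}).
\]
So $\varphi'$ and $\psi$ stay bounded, and by \eqref{eq:vdc} each of their Fourier coefficients tends to zero uniformly in $P$. The Fourier coefficients associated with $f$ decay rapidly, uniformly in $P$. Hence $Q_P(f,r_\omega)\to0$ uniformly.

We compute $Q_P(r_\omega)$ with \eqref{eq:Qreal}. The last sum there tends to zero, because $|\kappa_k|\to\infty$. So does the integral of $\varphi'\hat\varphi'$, by \eqref{eq:vdc} with $\theta=s\pm\hat s$. Finally, \eqref{eq:vdc} with $\theta=2s$ shows that the mean of $\frac12(\varphi'^2-|\psi|^2)$ tends to $D_{e,a}(P)$. All these limits are uniform in $P$.
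\end{proof}

\subsection{From the average to the minimum}

\begin{prop}\label{prop:cone}
Let $h\in C^0(\G)$ satisfy $\int_\G h\,dP>0$. There is a finite sum $D$ of functions of the form $D_{e,a}$ such that $h+D>0$ everywhere on $\G$.
\end{prop}

\begin{proof}
These finite sums form a convex cone $\mathcal C$ containing $0$. Suppose that $h+\mathcal C$ does not meet the open cone of strictly positive functions. By the Hahn--Banach theorem, there is a probability measure $\bar\mu$ on $\G$ such that $\int(h+D)\,d\bar\mu\leq0$ for all $D\in\mathcal C$. Therefore
\begin{equation}\label{eq:HB}
\int_\G h\,d\bar\mu\leq0,\qquad\text{and}\qquad\int_\G D_{e,a}\,d\bar\mu\leq0\quad\text{for all }e,a.
\end{equation}
Lift $\bar\mu$ to an invariant measure $\mu$ on $HS$, by spreading it uniformly along each circle in both orientations. The flow at time $\pi$ is $(u,v)\mapsto(-u,-v)$, so $\Omega^\mu$ and $\sigma^\mu$ are even.

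Let $e_u$ be the projection of $e$ to $T_uS$. Since $\langle e,v\rangle^2+\langle e,\nu\rangle^2=|e_u|^2$, we have
\[
\int_\G D_{e,a}\,d\bar\mu=\int_Sa(u)^2\left(\sigma^\mu_u(e_u,e_u)-|e_u|^2\right)d\Omega^\mu(u).
\]
As $a$ is arbitrary, \eqref{eq:HB} gives $\sigma^\mu_u(e_u,e_u)\leq|e_u|^2$ for $\Omega^\mu$-almost every $u\notin e^\perp$. Let $e$ run over a countable dense subset of $S$. We find that $\sigma^\mu_u$ is bounded above by the round metric for almost every $u$. Both have trace $2$, so they are equal.

Proposition \ref{prop:symbol} now gives $\bar\mu=dP$, which contradicts the first inequality in \eqref{eq:HB}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose a non-zero $Y\in\Harm_4$. By \eqref{eq:q4}, the function $P\mapsto Q_P(Y)$ has positive average. Proposition \ref{prop:cone} provides pairs $(e_j,a_j)$, $1\leq j\leq J$, and $\eta>0$ such that
\[
Q_P(Y)+\sum_{j=1}^JD_{e_j,a_j}(P)\geq2\eta\qquad\text{for all }P\in\G.
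\]
Add the corresponding corrugations to $Y$ one after the other. At each step, choose the frequency so that the error in Lemma \ref{lem:corr} is at most $\eta/J$. The resulting function $f$ is smooth and even, and $Q_P(f)\geq\eta$ for all $P$. We now keep $f$ fixed and apply Theorem \ref{thm:var} (ii).
\end{proof}

\section{Rigidity in higher dimension}\label{sec:rigid}

\subsection{Proof of Theorem \ref{thm:B}}

Write $F=F_f$. We first normalize $F$ by a linear map.

\begin{claim}
Up to replacing $\delta$ by $C\delta$, we may assume that $f_0=f_2=0$.
\end{claim}

\begin{proof}
To a symmetric matrix $B$, associate the projection to $\Harm_0\oplus\Harm_2$ of the function
\[
u\mapsto\log F(e^Bu)=\log|e^Bu|+f(e^Bu).
\]
When $f=0$, this map vanishes at $0$, and its differential there is the isomorphism $B\mapsto\langle Bu,u\rangle$. The term containing $f$ is a perturbation of size $O(\delta)$ in $C^1$. By the inverse function theorem, the map has a zero $B=O(\delta)$. The norm $F\circ e^B$ is isometric to $F$, and its logarithm is $O(\delta)$ in $C^{1,1}(S)$.
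\end{proof}

Below, $c$, $c_1$, $c_2$ and $C$ are positive constants depending only on $n$.

\begin{claim}\label{claim:weight}
If $f_0=f_2=0$, there is a probability density $W\leq2$ on $\G$ such that
\[
\int_\G Q_P(f)\,W(P)\,dP\leq-c\|f\|_1^2.
\]
\end{claim}

\begin{proof}
For even $m\geq4$, we have $p_m\leq p_4=3/(n^2-1)$. So \eqref{eq:qm} gives
\begin{equation}\label{eq:coercive}
q_m\leq q_4-\frac{n^2-2n-9}{2(n^2-1)}(\lambda_m-\lambda_4),
\end{equation}
and the fraction is positive for $n\geq5$. If $n\geq6$, then $q_4<0$ and we take $W=1$.

Let $n=5$, so that $q_4=0$. Write $f=f_4+g$. By \eqref{eq:coercive}, $\overline Q(f)\leq-c_1\|g\|_1^2$. So we may assume that $f_4\neq0$.

We check that $P\mapsto Q_P(f_4)$ is not identically zero. View $f_4$ as a harmonic quartic polynomial, and write $u(t)=ze^{it}+\bar ze^{-it}$, where $z\in\mathbb C^n$ satisfies $\sum z_j^2=0$ and $|z|^2=1/2$. The functions $\varphi$ and $\psi$ have degrees at most $4$ and $3$, so
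\[
Q_P(f_4)=48|\varphi_4|^2-2|\psi_3|^2.
\]
Here $\varphi_4=f_4(z)$, and $\psi_3$ is the projection to $P^\perp\otimes\mathbb C$ of the gradient of the polynomial $f_4$ at $z$. Choose $z$ maximizing $|f_4(z)|$. The maximum is positive, since a non-zero harmonic polynomial is not divisible by $\sum x_j^2$. Both constraints on $z$ are preserved to first order in the directions of $P^\perp\otimes\mathbb C$, so $\psi_3=0$ at the maximum. Hence $Q_P(f_4)>0$ for this plane.

Set $V(P):=Q_P(f_4)/\|f_4\|_1^2$. Its average is zero. By compactness of the unit sphere of $\Harm_4$, we have $|V|\leq C$ and $\int V^2\,dP\geq c_2$. Take $W=1-\tau V$. By \eqref{eq:bound},
\[
\int_\G Q_P(f)\,W\,dP\leq-c_1\|g\|_1^2-\tau c_2\|f_4\|_1^2+C\tau\left(\|f_4\|_1\|g\|_1+\|g\|_1^2\right).
\]
A small enough $\tau>0$, independent of $f$, proves the claim.
\end{proof}

Integrating Theorem \ref{thm:var} (i) against $W\,dP$, we get
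\[
\frac1{2\pi}\girth F\leq1-(c-C\delta)\|f\|_1^2.
\]
For small $\delta$, the right-hand side is less than $1$ unless $f=0$. This proves Theorem \ref{thm:B}.\qed

\subsection{Proof of Theorem \ref{thm:C}}\label{sec:infinite}

By the parallelogram law, a normed space that is not an inner product space contains a non-Euclidean plane. So the second assertion follows from the first.

Suppose that the first assertion fails for a non-Euclidean plane $(E,\|\cdot\|)$. Then there are normed spaces $Y_j\supset E$ with $\dim Y_j\to\infty$ and $\liminf\girth Y_j\geq2\pi$.

\begin{claim}\label{claim:model}
There is an $O(8)$-invariant norm $N$ on $E\oplus\R^8$, of girth at least $2\pi$, such that $N(e,0)=\|e\|$ and $N(0,h)=|h|$.
\end{claim}

\begin{proof}
We use two classical theorems; see \cite{MS}.
\begin{itemize}
\item (Dvoretzky) Given $M$ and $\eta>0$, every normed space $Y$ of large enough dimension admits a linear map $T\colon\R^M\to Y$ with $|h|\leq\|Th\|\leq(1+\eta)|h|$.
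\item (L\'evy--Milman) Given $J$ and $\eta>0$, if $M$ is large enough, then any $J$ functions that are $2$-Lipschitz on $\mathbb S^{M-1}$ all have oscillation at most $\eta$ on the unit sphere of some common $8$-dimensional subspace.
\end{itemize}
Apply the second theorem to the functions $h\mapsto\|e+rTh\|$, where $(e,r)$ runs over a finite $\eta$-net of $\{\|e\|+|r|\leq1\}\subset E\times\R$ and $T$ is given by the first theorem in some $Y_j$. Letting $\eta\to0$ and $j\to\infty$, we obtain uniformly Lipschitz seminorms $(e,h)\mapsto\|e+Th\|$ on $E\oplus\R^8$. A subsequence converges to an $O(8)$-invariant seminorm $N$ with the required restrictions.

Since $N(\pm e,\pm h)=N(e,h)$, convexity gives $N(e,h)\geq\max(\|e\|,|h|)$. So $N$ is a norm, and so are the approximating seminorms from some rank on. We conclude with (G1) and (G2).
\end{proof}

By (G1) and (G3), any space obtained from $N$ by taking subspaces, quotients and duals has girth at least $2\pi$. By Theorem \ref{thm:B}, we therefore have:
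\begin{itemize}
\item[$(\ast)$] In dimension at least five, non-Euclidean norms obtained in this way cannot converge in $C^{1,1}(S)$ to a Euclidean norm.
\end{itemize}

\begin{claim}\label{claim:sum}
We have $N(e,h)^2=\|e\|^2+|h|^2$.
\end{claim}

\begin{proof}
By symmetry, it is enough to show that $N$ is Euclidean on $\R e\oplus\R^8$ for each unit vector $e\in E$. Suppose that this fails for some $e$. The unit ball of that subspace is a body of revolution
\[
K=\{(s,h)\mid|s|\leq1,\ |h|\leq r(s)\}
\]
that is not an ellipsoid.

We first gain regularity by taking a quotient. For $0<b<1$, let $K_b\subset\R\oplus\R^7$ be the image of $K$ under $(s,h_1,h')\mapsto(s+bh_1,h')$. Then
\[
K_b=\bigcup_{|s_0|\leq1}\left\{(s,h')\ \Big|\ \frac{(s-s_0)^2}{b^2}+|h'|^2\leq r(s_0)^2\right\}.
\]
As $b\to0$, this tends to a body of revolution with the same profile $r$ as $K$. So we can fix $b$ such that $K_b$ is not an ellipsoid. A boundary point $(s,h')$ of $K_b$ lies on one of the ellipsoids above, with $r(s_0)\geq|h'|$. Hence it lies on a ball of radius $b^2|h'|$ contained in $K_b$. As $K_b$ is convex, its boundary is locally $C^{1,1}$ away from the axis. The square of its norm can thus be written $|x|^2\Phi(s/|x|)$, where $\Phi$ is even, continuous on $[-1,1]$, and locally $C^{1,1}$ on $(-1,1)$.

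We now take hyperplane sections. For $\gamma\in[0,1]$, the map $(s,h'')\mapsto(\gamma s,\sqrt{1-\gamma^2}\,s,h'')$ induces on $\R\oplus\R^6$ the norm given by
\[
N_\gamma(x)^2=|x|^2\,\Phi(\gamma s/|x|).
\]
This norm is Euclidean if and only if $\Phi(\xi)$ is of the form $A+B\xi^2$ on $[-\gamma,\gamma]$. The set of such $\gamma$ is an interval $[0,\gamma_0]$, and $\gamma_0<1$.

Take $A$ and $B$ corresponding to $\gamma_0$, with $B=0$ if $\gamma_0=0$, and set $\Psi(\xi):=\Phi(\xi)-A-B\xi^2$. Both $\Psi$ and $\Psi'$ vanish on $[-\gamma_0,\gamma_0]$. On the unit sphere,
\[
N_\gamma^2=A+B\gamma^2s^2+\Psi(\gamma s).
\]
For $\gamma_0<\gamma<1$, we have almost everywhere on the sphere
\[
\Hess\big(\Psi(\gamma s)\big)=\gamma^2\Psi''(\gamma s)\,ds\otimes ds+\gamma\Psi'(\gamma s)\Hess s.
\]
The first term vanishes unless $\gamma|s|\geq\gamma_0$, and in that case $\gamma^2|ds|^2=\gamma^2(1-s^2)\leq\gamma^2-\gamma_0^2$. Since $\Psi''$ is locally bounded, $\Psi(\gamma s)$ tends to zero in $C^{1,1}$ as $\gamma$ decreases to $\gamma_0$. So the non-Euclidean norms $N_\gamma$ converge in $C^{1,1}$ to the Euclidean norm $N_{\gamma_0}$, contradicting $(\ast)$.
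\end{proof}

We can now finish the proof. Identify $E$ with $\R^2$, and write $\oplus_2$ for the $\ell^2$-sum. For any norm $N'$ on $E$, any $k\geq2$ and any $\eta>0$, the map $(e,h)\mapsto(\eta e,e,h)$ is an isometric embedding
\[
\left(E,\sqrt{\eta^2N'^2+|\cdot|^2}\right)\oplus_2\R^{k-2}\longrightarrow(E,N')\oplus_2\R^k.
\]
By Claim \ref{claim:sum}, the space $(E\oplus\R^8,N)$ therefore contains $(E,N_1)\oplus_2\R^6$, where $N_1^2=\|\cdot\|^2+|\cdot|^2$. The norm $N_1$ is not Euclidean, and $N_1^2$ is strongly convex. So the dual norm $N_1^\ast$ is not Euclidean, and its square has a Lipschitz gradient.

The dual space $(E,N_1^\ast)\oplus_2\R^6$ contains in turn the six-dimensional spaces with squared norms
\[
\eta^2N_1^\ast(e)^2+|e|^2+|h|^2,\qquad(e,h)\in E\oplus\R^4.
\]
These norms are not Euclidean, and they converge in $C^{1,1}$ to the Euclidean norm as $\eta\to0$. This contradicts $(\ast)$ and proves Theorem \ref{thm:C}.\qed

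\subsection{Some open questions}

Theorem \ref{thm:A} shows that the maximal girth in dimension three is larger than $2\pi$, but the proof gives no useful estimate of it. \emph{What is its value?}

In dimension four, $q_4$ is still positive. However, there are then two directions normal to a great circle, so corrugations lower the average of $Q_P$, and Section \ref{sec:three} does not apply. \emph{Is there a four-dimensional space of girth larger than $2\pi$?}

Finally, the dimension $n_0$ in Theorem \ref{thm:C} depends on the plane $E$. \emph{Is there a finite dimension in which every normed space has girth at most $2\pi$?} By Dvoretzky's theorem, it would be enough to prove Theorem \ref{thm:B}, in a single dimension, with the $C^0$ norm in place of the $C^{1,1}$ norm.

\end{document}
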